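\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[theo]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\AVR}{AVR}
\newcommand{\R}{\mathrm{R}}
\newcommand{\cR}{\mathcal{R}}

\title[Sharp volume-curvature inequalities]{Sharp volume-curvature inequalities for Ricci expanders and nonnegatively curved Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an expanding gradient Ricci soliton with nonnegative curvature operator and asymptotic volume ratio $\theta$ satisfies $\log(1/\theta)\leq\max\R\leq1/\theta-1$. The upper bound is attained in every dimension, exactly by products of a surface with a Euclidean space. The lower bound is the best one that does not depend on the dimension. We deduce the same inequalities for the Type III constant $\sup t\R$ of the Ricci flow of any complete metric with bounded nonnegative curvature operator and Euclidean volume growth. The main tool is a new monotonicity formula.
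\end{abstract}
\maketitle

\section{Introduction}

When the curvature is nonnegative, a lower bound on volume is enough for the Ricci flow to produce an upper bound on curvature. This principle is due to Perelman \cite[Section 11]{Per}. It is central both to the analysis of singularities and to the smoothing of singular spaces. Its proofs argue by contradiction, so they do not say how much curvature a given amount of volume allows. We answer this question here, starting with the self-similar solutions that come out of cones.

An expanding gradient Ricci soliton, or Ricci expander, is a complete connected Riemannian manifold $(M^n,g)$, $n\geq2$, together with a smooth function $f$ such that
$$\nabla^2f=\Ric+\frac g2.$$
It is the time $1$ slice of a self-similar Ricci flow defined for $t>0$. We write $\R$ for the scalar curvature and $\omega_n$ for the volume of the Euclidean unit ball. If $\Ric\geq0$, the asymptotic volume ratio is
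$$\AVR(g):=\lim_{r\rightarrow+\infty}\frac{\vol B(x,r)}{\omega_nr^n}\in[0,1].$$

The basic examples are two dimensional, see \cite[Chap.~4]{CLN}. For $c\geq0$, put $p(x):=x+c(1-e^{-x})$ and let $\Sigma_c$ be the plane with
\begin{equation}\label{ex-2d}
g=\frac{dx^2}{p(x)}+\frac{4p(x)}{(1+c)^2}\,d\varphi^2,\qquad f=x,\qquad x\geq0,\quad\varphi\in\mathbb{R}/2\pi\mathbb{Z}.
\end{equation}
This Ricci expander has $\R=ce^{-f}$ and $\AVR=1/(1+c)$. In higher dimensions, nonnegatively curved expanders form infinite dimensional families. Indeed, Deruelle \cite{Der-Smo} showed that one comes out of every cone whose link is smooth, simply connected and has curvature operator at least one. Compactness of such families, as in \cite[Section 4]{Der-Com}, rests on an estimate $|\Rm|\leq C(n,\AVR(g))$ with an ineffective constant.

Our main result shows that the dimension plays no role in this estimate, and that the surfaces $\Sigma_c$ are extremal in all dimensions.

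\begin{theo}\label{theo-exp}
Let $(M^n,g,\nabla f)$ be an expanding gradient Ricci soliton with nonnegative curvature operator. Let $\R_0:=\max_M\R$ and $\theta:=\AVR(g)$. Then
\begin{equation}\label{main-ineq}
e^{-\R_0}\leq\theta\leq\frac{1}{1+\R_0}.
\end{equation}
Equality holds on the right if and only if $(M,g)$ is isometric to $\Sigma_{\R_0}\times\mathbb{R}^{n-2}$. It holds on the left if and only if $(M,g)$ is flat. Moreover,
\begin{equation}\label{main-ineq-dim}
\theta\geq\left(\frac{n}{2e\R_0}\right)^{n/2}\qquad\text{if }\R_0\geq\frac n2.
\end{equation}
\end{theo}

\begin{rk}\leavevmode
\begin{itemize}
\item The product of $m$ copies of $\Sigma_{\R_0/m}$ has $\theta=(1+\R_0/m)^{-m}$. Letting $m\to+\infty$ shows that no larger function of $\R_0$ alone can replace $e^{-\R_0}$. Letting $\R_0\to+\infty$ shows that the exponent in (\ref{main-ineq-dim}) is optimal in every even dimension.
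\item Nothing is assumed at infinity. The curvature need not decay, and the link of the asymptotic cone may be singular.
\item Since $|\Rm|\leq\R$ when $\Rm\geq0$, the full curvature tensor is bounded by $1/\theta-1$.
\end{itemize}
\end{rk}

We next drop self-similarity. Let $g_0$ be a complete metric with bounded nonnegative curvature operator and $\AVR(g_0)>0$. Schulze and Simon \cite{Sch-Sim} proved that its Ricci flow exists for all time and satisfies $|\Rm|\leq C(n,\AVR(g_0))/t$. Throughout, the Ricci flow of $g_0$ means the complete solution with bounded curvature on compact time intervals, which is unique by \cite{Che-Zhu}.

\begin{theo}\label{theo-flow}
Let $(M^n,g_0)$ be complete, with bounded nonnegative curvature operator and $\theta:=\AVR(g_0)>0$. Let $(g(t))_{t\geq0}$ be its Ricci flow. Then $\Lambda:=\sup_{M\times(0,+\infty)}t\R$ equals $\lim_{t\to+\infty}t\R(x,t)$ for every $x\in M$, and
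$$\log\frac1\theta\leq\Lambda\leq\frac1\theta-1.$$
Equality holds on the right if and only if $(M,g_0)$ is the Riemannian product of a surface with $\mathbb{R}^{n-2}$. If $\theta\leq e^{-n/2}$, one also has $\Lambda\geq\frac{n}{2e}\theta^{-2/n}$.
\end{theo}

In particular, since $0\leq2\Ric\leq\R g$, the flow satisfies
$$(t_1/t_2)^{\frac1\theta-1}g(t_1)\leq g(t_2)\leq g(t_1),\qquad0<t_1\leq t_2,$$
and the tip of $\Sigma_c$ shows that the exponent is optimal.

The lower bound can also be read as a noncollapsing theorem, with no volume assumption.

\begin{coro}\label{coro-III}
Let $(g(t))_{t\geq0}$ be a complete Ricci flow on $\mathbb{R}^n$ with bounded nonnegative curvature operator. If $t\R\leq\Lambda$, then $\AVR(g(0))\geq e^{-\Lambda}$.
\end{coro}

The upper bound localizes and tolerates some negative curvature. It then bounds the curvature at a point by the volume of an initial ball around that point.

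\begin{coro}\label{coro-loc}
Given $n\geq2$ and $v,\epsilon>0$, there is $\delta>0$ with the following property. Let $(M^n,g_0)$ be complete with bounded curvature, with $\Rm(g_0)\geq-1$, and with all unit balls of volume at least $v$. Then its Ricci flow exists on $[0,\delta]$, and
$$1+t\R(x,t)\leq(1+\epsilon)\frac{\omega_nr^n}{\vol_{g_0}B_{g_0}(x,r)}$$
for all $x\in M$, $0<r\leq\delta$ and $0<t\leq\delta r^2$.
\end{coro}

The earlier results closest to ours are the following.
\begin{itemize}
\item Curvature bounds in terms of volume appear in \cite{Per}, \cite{Sch-Sim} and \cite{Der-Com}, and under weaker curvature conditions in \cite{Cab-Wil} and \cite{Bam-Cab-Wil}. Their constants come from blow-up arguments and depend on the dimension.
\item Hamilton proved that expanders with positive Ricci curvature have $\theta>0$, see \cite[Proposition 9.46]{CLN}. This was extended by Carrillo and Ni \cite{Car-Ni}.
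\item On a nonnegatively curved K\"ahler expander, the Duistermaat--Heckman formula gives $\theta=\det(g+2\Ric)^{-1/2}$, evaluated at the critical point of $f$. This implies (\ref{main-ineq}) in that case. For exact formulas of this kind under nonnegative bisectional curvature, see Liu \cite{Liu} and Shi \cite{Shi}. These arguments rely on the complex structure.
\item The Gauss--Bonnet--Chern formula is applied to the link at infinity in \cite{Der-Com}. More recently, Xu \cite{Xu} used it to obtain sharp bounds on asymptotic integrals of the scalar curvature. Those are bounds on averages of curvature, whereas theorem \ref{theo-exp} is pointwise.
\end{itemize}

We do not determine the best lower bound for $\theta$ in a fixed dimension. The K\"ahler case suggests that it is $(1+2\R_0/n)^{-n/2}$ when $n$ is even.

The proof of theorem \ref{theo-exp} uses no compactness argument. We introduce a family of integrals $Q(s,\kappa)$, with $s>0$ and $0\leq\kappa\leq1$. For $\kappa=0$ it is a Gaussian volume, which tends to $\theta$ as $s\to0$. For $\kappa=1$ it is the integral of the Mathai--Quillen representative \cite{Mat-Qui} of the Euler class associated with a multiple of $\nabla f$. The soliton equation allows us to differentiate $Q$ in both parameters. Along one well chosen curve, this gives the lower bound. The upper bound comes from a weighted average of $Q$ in $\kappa$ which, after a correction, is nondecreasing in $s$ and goes from $\theta$ to $1/(1+\R_0)$.

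The paper is organized as follows. Section \ref{sec-id} contains the soliton identities, the algebraic inequalities and an integration by parts formula. Section \ref{sec-vol} contains the monotonicity formula (theorem \ref{theo-mono}) and the proof of theorem \ref{theo-exp}. Section \ref{sec-flow} proves theorem \ref{theo-flow} and its two corollaries.

\section{Soliton identities and Gauss--Bonnet integrands}\label{sec-id}

In sections \ref{sec-id} and \ref{sec-vol}, $(M^n,g,\nabla f)$ is a Ricci expander with $\Rm\geq0$, and $\theta=\AVR(g)$. Our sign convention is $R_{ijkl}=\langle R(e_i,e_j)e_l,e_k\rangle$, so that $K_{ij}:=R_{ijij}$ is a sectional curvature in an orthonormal frame. Symmetric $2$-tensors are identified with endomorphisms by means of $g$.

\subsection{Gaussian measures on Ricci expanders}

Since $\nabla^2f\geq g/2$, the function $f$ is proper and has a unique critical point $o$, and $M$ is diffeomorphic to $\mathbb{R}^n$. We normalize $f(o)=0$ and set $\R_0:=\R(o)$ and $r:=d(o,\cdot)$. The classical soliton identities, recalled in \cite[Section 2]{Der-Com}, read
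\begin{gather}
\Delta f=\frac n2+\R,\qquad\nabla\R=-2\Ric(\nabla f),\qquad|\nabla f|^2+\R=f+\R_0,\label{sol-id}\\
(\Delta+\nabla_{\nabla f})\Ric_{ik}=-\Ric_{ik}-2\sum_{j,l}R_{ijkl}\Ric_{jl}.\label{sol-ric}
\end{gather}
The flow lines of $-\nabla f$ converge to $o$, and $\R$ is nondecreasing along them. Thus $0\leq\R\leq\R_0$, and the curvature is bounded. Integrating $\nabla^2f\geq g/2$ and $|\nabla f|^2\leq f+\R_0$ along geodesics from $o$ gives
\begin{equation}\label{pot}
\frac{r^2}{4}\leq f\leq\frac{r^2}{4}+\sqrt{\R_0}\,r.
\end{equation}

The tensor $E:=\frac{\R}{2}g-\Ric$ is divergence free. It is nonnegative because the sectional curvature is, and it commutes with $\Ric$. Hence
$$q:=\langle E,\Ric\rangle=\frac{\R^2}{2}-|\Ric|^2\geq0,\qquad b:=\Ric(E\nabla f,\nabla f)\geq0.$$

For $s>0$ and $\kappa\in[0,1]$, define
$$U:=(1-\kappa)f+\kappa|\nabla f|^2,\qquad A:=g+2\kappa\Ric,\qquad d\nu=d\nu_{s,\kappa}:=\left(\frac{s}{4\pi}\right)^{n/2}e^{-sU}d\mu_g.$$
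By (\ref{sol-id}),
\begin{equation}\label{U-id}
U=f+\kappa(\R_0-\R),\qquad|\nabla f|^2-U=(1-\kappa)(\R_0-\R),\qquad\nabla U=A\nabla f.
\end{equation}
In particular $U\geq r^2/4$. All the integrands below grow at most polynomially, and so does the volume. This justifies differentiating under the integral sign and applying Stokes' theorem without boundary terms.

\begin{lemma}\label{lem-lim}
The measures $\nu_{s,\kappa}$ have the following properties.
\begin{enumerate}
\item $\nu_{s,\kappa}(M)\leq1$.
\item As $s\to0$, one has $\nu_{s,\kappa}(M)\to\theta$ and $\int\R\,d\nu_{s,\kappa}\to0$, uniformly in $\kappa$.
\item Let $H:=(g+2\Ric)(o)$. As $(s,\kappa)\to(+\infty,1)$, one has $\int\phi\,d\nu_{s,\kappa}\to\phi(o)/\det H$ for every bounded continuous function $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parametrize the complement of the cut locus of $o$ by $\xi\mapsto\exp_o(\xi/\sqrt s)$. The Jacobian of $\exp_o$ is at most $1$ there, so $\nu_{s,\kappa}$ has density at most $(4\pi)^{-n/2}e^{-|\xi|^2/4}$. This proves (1). As $(s,\kappa)\to(+\infty,1)$, the density converges pointwise to $(4\pi)^{-n/2}e^{-|H\xi|^2/4}$, and (3) follows by dominated convergence.

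For (2) we may take $\kappa=0$, since $e^{-s\R_0}\nu_{s,0}\leq\nu_{s,\kappa}\leq\nu_{s,0}$. Let $V(t):=\vol\{f\leq t\}$. By (\ref{pot}), the ratio $V(t)/(\omega_n(4t)^{n/2})$ is at most $1$ and tends to $\theta$ as $t\to+\infty$. Therefore, as $s\to0$,
\begin{align*}
\nu_{s,0}(M)&=\left(\frac{s}{4\pi}\right)^{n/2}\int_0^\infty e^{-x}V(x/s)\,dx\longrightarrow\theta,\\
\int sf\,d\nu_{s,0}&=\left(\frac{s}{4\pi}\right)^{n/2}\int_0^\infty(x-1)e^{-x}V(x/s)\,dx\longrightarrow\frac n2\theta.
\end{align*}
Integration by parts and (\ref{sol-id}) give
$$\int\left(\frac n2+\R\right)d\nu_{s,0}=\int s|\nabla f|^2d\nu_{s,0}=\int sf\,d\nu_{s,0}+O(s).$$
Hence $\int\R\,d\nu_{s,0}\to0$.
\end{proof}

\subsection{Algebraic inequalities}

A double form of type $(j,k)$ is an element of $\Lambda^jT^*M\otimes\Lambda^kT^*M$. The product is given by
$$(\alpha\otimes\beta)(\alpha'\otimes\beta')=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta').$$
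The forms of types $(j,j)$ span a commutative algebra, in which we take exponentials. For a double form $\Omega$, we denote by $[\Omega]$ the coefficient of $d\mu_g\otimes d\mu_g$ in its component of type $(n,n)$.

Call a double form \emph{nonnegative} if it is a sum of terms $\alpha\otimes\alpha$ with $\alpha$ homogeneous. This notion does not involve the metric. Products of nonnegative forms are nonnegative, and $[\Omega]\geq0$ if $\Omega$ is nonnegative. Positive semidefinite $2$-tensors are nonnegative forms of type $(1,1)$. The assumption $\Rm\geq0$ says that
$$\cR:=\frac12\sum_{i,j,k,l}R_{ijkl}\,(e^i\wedge e^j)\otimes(e^k\wedge e^l)$$
is nonnegative. For $\kappa\in[0,1]$ and $\sigma\geq0$, define the following smooth functions on $M$:
$$P:=[e^{A+\sigma\cR}],\qquad S:=\frac12\partial_\kappa P=[\Ric\,e^{A+\sigma\cR}],\qquad T:=\partial_\sigma P=[\cR\,e^{A+\sigma\cR}].$$

Choose an orthonormal basis diagonalizing $\Ric$, with eigenvalues $\rho_i$. Then
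\begin{equation}\label{P-exp}
P=\sum_{\substack{I\subset\{1,\dots,n\}\\|I|\text{ even}}}\sigma^{|I|/2}m_I\prod_{i\notin I}(1+2\kappa\rho_i),
\end{equation}
where $m_I\geq0$ is the coefficient of $e^I\otimes e^I$ in $e^{\cR}$. In particular $m_\emptyset=1$ and $m_{\{i,j\}}=2K_{ij}$.

\begin{lemma}\label{lem-alg}
The following inequalities hold pointwise.
\begin{enumerate}
\item $0\leq T\leq S\leq\R P$. The last inequality is strict if $\kappa\R>0$.
\item $\kappa S+\sigma T\leq\frac n2P$.
\item $S\geq\R(1+\kappa\R)+2(\kappa+\kappa^2\R+\sigma)q$ and $T\geq\R+4\kappa q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{P-exp}), $P$ is a combination of monomials $\kappa^j\sigma^k$, $j+2k\leq n$, with nonnegative coefficients. This gives $S,T\geq0$ and (2). Differentiating the products in (\ref{P-exp}) and using $\sum_i\rho_i/(1+2\kappa\rho_i)\leq\R$ gives $S\leq\R P$. The term $I=\emptyset$ makes this strict when $\kappa\R>0$.

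To prove (3), we compute the first coefficients of $P$. Those of $\kappa$ and $\sigma$ are $2\R$ and $\R$. Those of $\kappa^2$ and $\kappa\sigma$ are respectively
$$4\sum_{i<j}\rho_i\rho_j=\R^2+2q,\qquad4\sum_{i<j}K_{ij}(\R-\rho_i-\rho_j)=2\R^2-4|\Ric|^2=4q.$$
The coefficient of $\kappa^3$ is $8\sum_{i<j<k}\rho_i\rho_j\rho_k$, and Newton's formula gives
$$12\sum_{i<j<k}\rho_i\rho_j\rho_k=2\R^3-6\R|\Ric|^2+4\sum_i\rho_i^3=2\R q+\sum_i\rho_i(\R-2\rho_i)^2\geq2\R q.$$
Differentiating $P$ and discarding the other monomials proves (3).

It remains to show that $T\leq S$. We use the positivity of the Weitzenb\"ock curvature term, due to Gallot and Meyer \cite{Gal-Mey}, with the inner product $A$ in place of $g$. Divide the $i$-th vector of our basis by $\sqrt{1+2\kappa\rho_i}$, so that the basis becomes $A$-orthonormal. For the rest of this proof, components and adjoints refer to the new basis. The tensor $B_{il}:=\sum_jR_{ijlj}$ satisfies $B\leq\Ric$, because $A\geq g$ and the sectional curvature is nonnegative.

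Identify $\alpha\otimes\beta$ with the endomorphism $\gamma\mapsto\langle\beta,\gamma\rangle_A\,\alpha$ of the exterior algebra. Let $\varepsilon_i$ be exterior multiplication by $e^i$, and let $\iota_i$ be its adjoint. The form $e^A=\sum_Ie^I\otimes e^I$ corresponds to the identity, and
$$(B-\cR)e^A=\sum B_{il}\,\varepsilon_i\iota_l+\frac12\sum R_{ikjl}\,\varepsilon_i\varepsilon_k\iota_j\iota_l.$$
Since $\Rm\geq0$, we can write $R_{ijkl}=\sum_mX^m_{ij}X^m_{kl}$ with skew-symmetric matrices $X^m$. The operators $L_m:=\sum X^m_{ij}\varepsilon_i\iota_j$ are skew-adjoint. From $\iota_j\varepsilon_k=\delta_{jk}-\varepsilon_k\iota_j$ we get
$$\sum_mL_m^*L_m=-\sum R_{ijkl}\,\varepsilon_i\iota_j\varepsilon_k\iota_l=\sum B_{il}\,\varepsilon_i\iota_l+\frac12\sum(R_{ijkl}-R_{ilkj})\,\varepsilon_i\varepsilon_k\iota_j\iota_l.$$
By the first Bianchi identity, $R_{ijkl}-R_{ilkj}=R_{ikjl}$. So $(B-\cR)e^A=\sum_mL_m^*L_m$ is a nonnegative double form, and
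$$S-T=[(\Ric-B)e^{A+\sigma\cR}]+[(B-\cR)e^Ae^{\sigma\cR}]\geq0.\qedhere$$
\end{proof}

\subsection{An integration by parts formula}

From now on, $P$, $S$ and $T$ are evaluated at
$$\sigma=\kappa/s.$$
With this choice, the curvature terms produced by commuting derivatives cancel. When $\kappa=1$, the next computation is the usual transgression of the Mathai--Quillen form.

\begin{prop}\label{prop-ibp}
For all $s>0$ and $\kappa\in[0,1]$,
\begin{equation}\label{ibp}
\int\left(\frac n2P-\sigma T+(1-\kappa)S\right)d\nu=\int s|\nabla f|^2P\,d\nu.
\end{equation}
\end{prop}

\begin{proof}
Let $D:=\sum_i(e^i\otimes1)\nabla_i$ be the exterior covariant derivative in the first factor. Let $\iota$ be the interior product with $\nabla f$ in the second factor. We have $Dg=0$, and $D\cR=0$ by the second Bianchi identity. The Ricci identity gives
$$D(\nabla^2f)=\frac12\sum R_{ijkl}\nabla_lf\,(e^i\wedge e^j)\otimes e^k=-\frac12\iota\cR.$$
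Set $\omega:=A+\sigma\cR=(1-\kappa)g+2\kappa\nabla^2f+\sigma\cR$. Then $D\omega=-\kappa\,\iota\cR$, while $\iota\omega=dU\otimes1+\sigma\,\iota\cR$ by (\ref{U-id}). Since $s\sigma=\kappa$,
$$(D+s\iota)\omega=s\,dU\otimes1.$$
If $\alpha$ and $\beta$ have types $(j,j)$ and $(k,k)$, then $D(\alpha\beta)=(D\alpha)\beta+(D\beta)\alpha$, and the same rule holds for $\iota$. Consequently $\Omega:=e^{-sU}e^{\omega}$ satisfies $D\Omega=-s\,\iota\Omega$. It follows that
$$D\big((1\otimes df)\Omega\big)=(\nabla^2f)\Omega-s(1\otimes df)\,\iota\Omega.$$
Write the component of type $(n-1,n)$ of $(1\otimes df)\Omega$ as $\eta\otimes d\mu_g$. In type $(n,n)$, the last identity says that
$$d\eta=\big([(\nabla^2f)e^\omega]-s|\nabla f|^2P\big)e^{-sU}d\mu_g.$$
Now $\nabla^2f=\frac12A+(1-\kappa)\Ric$, and counting degrees gives $[Ae^\omega]+2\sigma T=nP$. Hence $[(\nabla^2f)e^\omega]=\frac n2P-\sigma T+(1-\kappa)S$. Stokes' theorem yields (\ref{ibp}).
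\end{proof}

\section{Volume estimates}\label{sec-vol}

\subsection{Variation formulas}

Define
$$Q(s,\kappa):=\int P\,d\nu_{s,\kappa},\qquad Z(s,\kappa):=\int(1+\kappa\R)\,d\nu_{s,\kappa}.$$
Both equal $\nu_{s,0}(M)$ when $\kappa=0$.

\begin{prop}\label{prop-var}
One has
\begin{align}
\partial_\kappa Q&=\int\left(2S+\frac Ts-s(\R_0-\R)P\right)d\nu,\label{Qk}\\
s\partial_sQ&=(1-\kappa)\int\big(s(\R_0-\R)P-S\big)\,d\nu,\label{Qs}\\
\partial_\kappa Z&=\int\big(\R-s(\R_0-\R)(1+\kappa\R)\big)\,d\nu,\label{Zk}\\
s\partial_sZ+(1-\kappa)\partial_\kappa Z&=\int(4s\kappa^2b-2\kappa q)\,d\nu.\label{Zs}
\end{align}
\end{prop}

\begin{proof}
Formulas (\ref{Qk}) and (\ref{Zk}) follow from $\partial_\kappa U=\R_0-\R$ and $\sigma=\kappa/s$. Similarly,
$$s\partial_sQ=\int\left(\frac n2P-\sigma T-sUP\right)d\nu,$$
and (\ref{Qs}) follows from (\ref{ibp}) and (\ref{U-id}).

For the last formula, observe that
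\begin{align*}
\langle g+2\kappa E,\nabla^2f\rangle&=\frac n2(1+\kappa\R)+(1-\kappa)\R+2\kappa q,\\
(g+2\kappa E)\circ A&=(1+\kappa\R)g+4\kappa^2E\circ\Ric.
\end{align*}
Since $E$ is divergence free, integrating the divergence of $e^{-sU}(g+2\kappa E)\nabla f$ gives
$$\int\left(\frac n2-s|\nabla f|^2\right)(1+\kappa\R)\,d\nu=\int\big(4s\kappa^2b-2\kappa q-(1-\kappa)\R\big)\,d\nu.$$
We also have $s\partial_sZ=\int(\frac n2-sU)(1+\kappa\R)\,d\nu$. Together with (\ref{U-id}) and (\ref{Zk}), these two identities give (\ref{Zs}).
\end{proof}

It will be convenient to use the variable $a:=s(1-\kappa)\in[0,s]$. We write
$$\kappa=1-\frac as,\qquad\widehat Q(s,a):=Q(s,\kappa),\qquad\widehat Z(s,a):=Z(s,\kappa).$$
Differentiation in $s$ at fixed $a$ is the operator $\partial_s+\frac{1-\kappa}{s}\partial_\kappa$. So (\ref{Qk}) and (\ref{Qs}) give
\begin{equation}\label{Qhat}
\partial_s\widehat Q=\frac{a}{s^2}\int\left(S+\frac Ts\right)d\nu.
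\end{equation}

\begin{coro}\label{coro-Q}
For every $a>0$, $\lim_{s\to+\infty}\widehat Q(s,a)=1$. For all $s>0$ and $0\leq\kappa<1$,
$$\kappa^{n/2}\leq Q(s,\kappa)\leq1.$$
\end{coro}

\begin{proof}
Fix $a>0$ and let $s\to+\infty$. Then $\kappa\to1$ and $\sigma\to0$, so $P\to\det(g+2\Ric)$ uniformly on $M$. Lemma \ref{lem-lim}(3) gives the limit.

Now parametrize the curve $s(1-\kappa)=a$ by $\kappa$. We have $d\kappa/ds=a/s^2$, so (\ref{Qhat}) and lemma \ref{lem-alg}(2) give
$$0\leq\kappa\frac{dQ}{d\kappa}=\int(\kappa S+\sigma T)\,d\nu\leq\frac n2Q.$$
Along this curve, $Q$ is therefore nondecreasing and $\kappa^{-n/2}Q$ is nonincreasing. Both tend to $1$ as $\kappa\to1$.
\end{proof}

\subsection{Lower bounds on the asymptotic volume ratio}

\begin{prop}\label{prop-low}
For every $\kappa\in(0,1]$, one has $\theta\geq\kappa^{n/2}e^{-\kappa\R_0}$. If $\R_0>0$, then $\theta>e^{-\R_0}$.
\end{prop}

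\begin{proof}
We follow the curve $s=\kappa/(1-\kappa)$, on which $\sigma=1-\kappa$ and $1/\kappa=1+1/s$. Let $G(\kappa):=Q(\kappa/(1-\kappa),\kappa)$ for $0<\kappa<1$. By (\ref{Qk}) and (\ref{Qs}),
\begin{align*}
G'(\kappa)&=\partial_\kappa Q+\left(1+\frac1s\right)\int\big(s(\R_0-\R)P-S\big)\,d\nu\\
&=\R_0G-\int\left((\R P-S)+\frac{S-T}{s}\right)d\nu.
\end{align*}
By lemma \ref{lem-alg}(1), $e^{-\kappa\R_0}G$ is nonincreasing, and it is strictly decreasing if $\R_0>0$.

Since $\kappa,\sigma\leq1$ and $|\Rm|\leq\R\leq\R_0$, we have $0\leq P-1\leq C(n,\R_0)\R$ along the curve. Lemma \ref{lem-lim}(2) then shows that $G(\kappa)\to\theta$ as $\kappa\to0$. Using corollary \ref{coro-Q}, we obtain
$$\theta\geq e^{-\kappa\R_0}G(\kappa)\geq e^{-\kappa\R_0}\kappa^{n/2}.$$
Letting $\kappa\to1$ gives $\theta\geq e^{-\R_0}$. If $\R_0>0$, strict monotonicity makes this inequality strict.
\end{proof}

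\subsection{A monotonicity formula}

\begin{theo}\label{theo-mono}
The function
$$\Phi(s):=\int_0^se^{-(1+\R_0)a}\left(\widehat Q(s,a)+\frac{1-a}{s}\widehat Z(s,a)\right)da$$
is nondecreasing on $(0,+\infty)$. More precisely, with $\kappa=1-a/s$,
\begin{equation}\label{mono}
\Phi'(s)\geq\frac{2}{s^2}\int_Mq\left(\int_0^sa\kappa(2-\kappa)e^{-a(1+\R)}da\right)d\nu_{s,1}.
\end{equation}
Moreover,
$$\lim_{s\to0}\Phi(s)=\theta,\qquad\lim_{s\to+\infty}\Phi(s)=\frac{1}{1+\R_0}.$$
\end{theo}

\begin{proof}
Write $\lambda:=1+\R_0$. We begin with the limits. For $0<a\leq s$ we have $0\leq\widehat Q\leq1$ and $0\leq\widehat Z\leq\lambda$. As $s\to0$, the contribution of $\widehat Q$ is at most $s$, and that of $\widehat Z$ tends to $\theta$ by lemma \ref{lem-lim}(2). As $s\to+\infty$, the contribution of $\widehat Z$ is $O(1/s)$. That of $\widehat Q$ tends to $1/\lambda$, by corollary \ref{coro-Q} and dominated convergence.

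We now compute $\Phi'$. Set
$$W:=S+\frac Ts-\R\left(1+\kappa\R+\frac1s\right).$$
Since $\sigma=\kappa/s$, lemma \ref{lem-alg}(3) gives
\begin{equation}\label{W}
W\geq\left(2\kappa+2\kappa^2\R+\frac{6\kappa}{s}\right)q.
\end{equation}
By (\ref{Zk}), $\R_0\widehat Z-\partial_a\widehat Z=\int\R(1+\kappa\R+1/s)\,d\nu$. Hence (\ref{Qhat}) and (\ref{Zs}) become
$$\partial_s\widehat Q=\frac{a}{s^2}\left(\R_0\widehat Z-\partial_a\widehat Z+\int W\,d\nu\right),\qquad\partial_s\widehat Z=\frac1s\int(4s\kappa^2b-2\kappa q)\,d\nu.$$
Using $\widehat Q(s,s)=\widehat Z(s,s)$, we obtain
\begin{align*}
s^2\Phi'(s)={}&se^{-\lambda s}\widehat Z(s,s)+\int_0^se^{-\lambda a}\big((\lambda a-1)\widehat Z-a\,\partial_a\widehat Z\big)\,da\\
&+\int_0^se^{-\lambda a}\int_M\big(aW+(1-a)(4s\kappa^2b-2\kappa q)\big)\,d\nu_{s,\kappa}\,da.
\end{align*}
The integrand in the first line is $-\partial_a(ae^{-\lambda a}\widehat Z)$, so the two terms of that line cancel. Furthermore, (\ref{U-id}) gives
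$$e^{-\lambda a}d\nu_{s,\kappa}=e^{-a(1+\R)}d\nu_{s,1}.$$
Therefore $s^2\Phi'(s)=\int_M(4sb\,I_1+I_2)\,d\nu_{s,1}$, where
$$I_1:=\int_0^s(1-a)\kappa^2e^{-a(1+\R)}da,\qquad I_2:=\int_0^s\big(aW-2(1-a)\kappa q\big)e^{-a(1+\R)}da.$$

We estimate $I_1$ and $I_2$ at each point of $M$. The function $a\mapsto\kappa^2e^{-a\R}$ is nonincreasing and vanishes at $a=s$. Since $(1-a)e^{-a}=\partial_a(ae^{-a})$, integration by parts gives
$$I_1=-\int_0^sae^{-a}\,\partial_a(\kappa^2e^{-a\R})\,da\geq0.$$
Next, (\ref{W}) gives
$$I_2\geq q\int_0^s\left(4a\kappa+2a\kappa^2\R+\frac{6a\kappa}{s}-2\kappa\right)e^{-a(1+\R)}da.$$
On the other hand, $\kappa^2=\kappa-a\kappa/s$, so
$$0=\int_0^s\partial_a\big(2a\kappa^2e^{-a(1+\R)}\big)\,da=\int_0^s\left(2\kappa-\frac{6a\kappa}{s}-2a\kappa^2(1+\R)\right)e^{-a(1+\R)}da.$$
Adding $q$ times this identity to the previous inequality yields
$$I_2\geq q\int_0^sa(4\kappa-2\kappa^2)e^{-a(1+\R)}da.$$
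Since $b\geq0$, this proves (\ref{mono}).
\end{proof}

\subsection{Rigidity}

\begin{lemma}\label{lem-rig}
If $q\equiv0$, then $(M,g)$ is isometric to $\Sigma_{\R_0}\times\mathbb{R}^{n-2}$.
\end{lemma}

\begin{proof}
If $\R_0=0$, then $M$ is flat and simply connected. Assume $\R_0>0$. By (\ref{sol-id}),
$$\langle\nabla(e^f\R),\nabla f\rangle=2e^fE(\nabla f,\nabla f)\geq0,$$
so $\R\geq\R_0e^{-f}>0$. Each term of $q=\sum_i\rho_i(\R/2-\rho_i)$ is nonnegative, hence zero. Thus $\Ric$ has the eigenvalue $\R/2$ with multiplicity two, and its kernel is a smooth distribution of rank $n-2$.

Let $X$ be a local section of this kernel. Differentiating $\Ric(X)=0$ and using (\ref{sol-ric}), we find
$$2\sum_i\Ric(\nabla_iX,\nabla_iX)=\big((\Delta+\nabla_{\nabla f})\Ric\big)(X,X)=-2\sum_j\rho_j\Rm(X,e_j,X,e_j)\leq0.$$
So the kernel is parallel. By the de Rham theorem, $M=N^2\times\mathbb{R}^{n-2}$.

The slice $N$ through $o$ is totally geodesic, so $\nabla^2f=\frac12(1+\R)g$ on $N$. The vector field obtained by rotating $\nabla f$ through a right angle is then a Killing field of $N$, and $N$ is rotationally symmetric about $o$. On $N$, the identities (\ref{sol-id}) give $\R=\R_0e^{-f}$ and $|\nabla f|^2=f+\R_0(1-e^{-f})$. Using $f$ as a radial coordinate, and smoothness at $o$ to normalize the angle, we obtain (\ref{ex-2d}) with $c=\R_0$.
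\end{proof}

\begin{proof}[Proof of theorem \ref{theo-exp}]
Proposition \ref{prop-low} gives the left inequality in (\ref{main-ineq}) together with its equality case. It also gives (\ref{main-ineq-dim}), by taking $\kappa=n/(2\R_0)$.

Theorem \ref{theo-mono} gives $\theta\leq1/(1+\R_0)$. If equality holds, then $\Phi$ is constant, so $q\equiv0$ by (\ref{mono}), and lemma \ref{lem-rig} applies. Conversely, $\Sigma_{\R_0}\times\mathbb{R}^{n-2}$ has asymptotic volume ratio $1/(1+\R_0)$.
\end{proof}

\begin{rk}
The upper bound and its rigidity do not use the inequality $T\leq S$. They only need nonnegative sectional curvature and $m_I\geq0$. For $|I|=4$, the number $m_I$ is a positive multiple of the Gauss--Bonnet integrand of the curvature tensor restricted to a $4$-plane. By a result of Milnor \cite{Chern}, it is nonnegative when the sectional curvature is. For $n\leq5$, this part of theorem \ref{theo-exp} therefore holds under nonnegative sectional curvature.
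\end{rk}

\section{A priori estimates along the Ricci flow}\label{sec-flow}

We pass from solitons to general flows by means of two known results. The first is Hamilton's Harnack inequality \cite{Ham-Har}. A complete Ricci flow with bounded nonnegative curvature operator satisfies
\begin{equation}\label{harnack}
t_2\R(x_2,t_2)\geq t_1\R(x_1,t_1)\exp\left(-\frac{d_{g(t_1)}(x_1,x_2)^2}{2(t_2-t_1)}\right),\qquad0<t_1<t_2.
\end{equation}
The second describes the flow for large times.

\begin{theo}[Schulze--Simon {\cite[Theorems 1.2 and 1.4]{Sch-Sim}}]\label{theo-SS}
Let $(M^n,g_0)$ be as in theorem \ref{theo-flow}, and let $x\in M$. The Ricci flow of $g_0$ exists for all $t\geq0$, has nonnegative curvature operator, and satisfies $|\Rm|\leq C/t$.

Along some sequence $t_i\to+\infty$, the flows $(M,t_i^{-1}g(t_it),x)$ converge smoothly to a flow $(N,h(t),y)_{t>0}$. This limit is the self-similar flow of an expanding gradient Ricci soliton $h(1)$ with nonnegative curvature operator, and $\AVR(h(1))=\AVR(g_0)$. As $t\to0$, $(N,h(t),y)$ converges in the pointed Gromov--Hausdorff sense to the asymptotic cone of $(M,g_0)$.
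\end{theo}

\begin{proof}[Proof of theorem \ref{theo-flow}]
By (\ref{harnack}), $t\R(x,t)$ is nondecreasing in $t$. Letting $t_2\to+\infty$ in (\ref{harnack}) shows that its limit is at least $t_1\R(x_1,t_1)$ for every $(x_1,t_1)$. The limit is therefore $\Lambda$.

It follows that the expander $h(1)$ of theorem \ref{theo-SS} has scalar curvature at most $\Lambda$, with equality at $y$. Its asymptotic volume ratio is $\theta$. All the inequalities now follow from theorem \ref{theo-exp}. For the last one, note that $\theta\leq e^{-n/2}$ forces $\Lambda\geq n/2$.

Assume $\Lambda=1/\theta-1$. By theorem \ref{theo-exp}, each $(N,h(t))$ splits off $\mathbb{R}^{n-2}$. Letting $t\to0$, so does the asymptotic cone of $(M,g_0)$. This cone is the cone over the space of rays from $x$, where the angle between two rays is the limit of their comparison angles, see \cite{Gui-Kap}. By Toponogov's theorem, comparison angles are nonincreasing with the scale. So two rays that make an angle $\pi$ at infinity form a line in $M$. The cone contains $n-2$ mutually orthogonal lines through its vertex. Applying the splitting theorem to them one after the other shows that $(M,g_0)$ splits off $\mathbb{R}^{n-2}$.

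Conversely, if $g_0$ splits off $\mathbb{R}^{n-2}$, then so does $g(t)$, by uniqueness. The identity $\R^2=2|\Ric|^2$ then holds along the flow and passes to $h(1)$. Lemma \ref{lem-rig} gives $\theta=1/(1+\Lambda)$.
\end{proof}

For the corollaries, we also need the standard distance estimate \cite[Lemma 8.3]{Per}. On a complete Ricci flow with $|\Rm|\leq C/t$,
\begin{equation}\label{dist}
d_{g(0)}\leq d_{g(t)}+C'\sqrt t,\qquad C'=C'(n,C).
\end{equation}

\begin{proof}[Proof of corollary \ref{coro-III}]
We may assume $\Lambda>0$. By theorem \ref{theo-flow}, it suffices to show that $\AVR(g(0))>0$.

A complete metric on $\mathbb{R}^n$ with sectional curvature in $[0,K]$ has injectivity radius at least $\pi/\sqrt K$, by Sharafutdinov \cite{Sha}. We apply this to $g(t)$ with $K=\Lambda/(2t)$. Volume comparison then gives
$$\vol_{g(t)}B_{g(t)}(x,\sqrt t)\geq c(n,\Lambda)\,t^{n/2},\qquad c(n,\Lambda)>0.$$
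By (\ref{dist}), this ball lies in $B_{g(0)}(x,(1+C')\sqrt t)$. Since $g(t)\leq g(0)$, the latter ball has $g(0)$-volume at least $c(n,\Lambda)t^{n/2}$. We conclude by letting $t\to+\infty$.
\end{proof}

\begin{proof}[Proof of corollary \ref{coro-loc}]
By \cite[Theorem 1]{Bam-Cab-Wil}, there are $\tau,C>0$, depending only on $n$ and $v$, such that the flow exists on $[0,\tau]$ with $\Rm\geq-C$ and $|\Rm|\leq C/t$. Together with (\ref{dist}), and after enlarging $C'$, this gives
\begin{equation}\label{dist2}
d_{g(0)}-C'\sqrt t\leq d_{g(t)}\leq e^{C't}d_{g(0)}.
\end{equation}

Suppose the statement fails. Then there are flows $g_i(t)$, points $x_i$, radii $r_i\to0$ and times $t_i$ with $t_i/r_i^2\to0$ such that
$$1+t_i\R_{g_i}(x_i,t_i)>\frac{1+\epsilon}{\theta_i},\qquad\theta_i:=\frac{\vol_{g_i(0)}B_{g_i(0)}(x_i,r_i)}{\omega_nr_i^n}.$$
By the Bishop--Gromov theorem, we may assume that $\theta_i\to\theta\in(0,1]$. Set $h_i(t):=t_i^{-1}g_i(t_it)$, and let $v_i(t,\rho)$ be the $h_i(t)$-volume of $B_{h_i(t)}(x_i,\rho)$ divided by $\omega_n\rho^n$. The same theorem gives $\liminf_iv_i(0,\rho)\geq\theta$ for each $\rho>0$. We claim that
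\begin{equation}\label{vol-claim}
\liminf_{\rho\to+\infty}\,\liminf_{i\to+\infty}v_i(t,\rho)\geq\theta\qquad\text{for each }t>0.
\end{equation}

If not, there are $\eta>0$, radii $\rho_j\to+\infty$ and indices $i_j$ such that $\rho_j\sqrt{t_{i_j}}\leq r_{i_j}$, $i_j\to+\infty$ and $v_{i_j}(t,\rho_j)\leq\theta-\eta$. The first condition ensures that $\liminf_jv_{i_j}(0,\rho_j)\geq\theta$. The metrics $\rho_j^{-2}h_{i_j}(0)$ and $\rho_j^{-2}h_{i_j}(t)$ have Ricci curvature uniformly bounded from below. By (\ref{dist2}), they subconverge to the same pointed Gromov--Hausdorff limit, which is noncollapsed. By volume convergence \cite{Che-Col}, the volumes of their unit balls have the same limit. This is a contradiction, which proves (\ref{vol-claim}).

The bounds (\ref{vol-claim}) and $|\Rm(h_i(t))|\leq C/t$ give a uniform lower bound on the injectivity radius of $h_i(1)$ at $x_i$. By Hamilton's compactness theorem \cite{Ham-Com}, a subsequence converges to a complete flow $(N,h(t),y)_{t>0}$ with
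$$\Rm\geq0,\qquad|\Rm|\leq\frac Ct,\qquad\AVR(h(t))\geq\theta,\qquad1+\R_h(y,1)\geq\frac{1+\epsilon}{\theta}.$$
For $0<t<1$, theorem \ref{theo-flow} with initial metric $h(t)$ gives $(1-t)\R_h(y,1)\leq1/\theta-1$. Letting $t\to0$ contradicts the last inequality above.
\end{proof}

\begin{thebibliography}{BCRW19}

\bibitem[BCRW19]{Bam-Cab-Wil}
R.~H. Bamler, E.~Cabezas-Rivas and B.~Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019), 95--126.

\bibitem[CRW15]{Cab-Wil}
E.~Cabezas-Rivas and B.~Wilking, \emph{How to produce a Ricci flow via Cheeger--Gromoll exhaustion}, J. Eur. Math. Soc. 17 (2015), 3153--3194.

\bibitem[CN09]{Car-Ni}
J.~A. Carrillo and L.~Ni, \emph{Sharp logarithmic Sobolev inequalities on gradient solitons and applications}, Comm. Anal. Geom. 17 (2009), 721--753.

\bibitem[CC97]{Che-Col}
J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997), 406--480.

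\bibitem[CZ06]{Che-Zhu}
B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006), 119--154.

\bibitem[Che55]{Chern}
S.-S. Chern, \emph{On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg 20 (1955), 117--126.

\bibitem[CLN06]{CLN}
B.~Chow, P.~Lu and L.~Ni, \emph{Hamilton's Ricci flow}, Graduate Studies in Mathematics 77, Amer. Math. Soc., 2006.

\bibitem[Der14]{Der-Com}
A.~Deruelle, \emph{Asymptotic estimates and compactness of expanding gradient Ricci solitons}, arXiv:1411.2366.

\bibitem[Der16]{Der-Smo}
A.~Deruelle, \emph{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. 26 (2016), 188--249.

\bibitem[GM75]{Gal-Mey}
S.~Gallot and D.~Meyer, \emph{Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne}, J. Math. Pures Appl. 54 (1975), 259--284.

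\bibitem[GK95]{Gui-Kap}
L.~Guijarro and V.~Kapovitch, \emph{Restrictions on the geometry at infinity of nonnegatively curved manifolds}, Duke Math. J. 78 (1995), 257--276.

\bibitem[Ham93]{Ham-Har}
R.~S. Hamilton, \emph{The Harnack estimate for the Ricci flow}, J. Differential Geom. 37 (1993), 225--243.

\bibitem[Ham95]{Ham-Com}
R.~S. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995), 545--572.

\bibitem[Liu24]{Liu}
G.~Liu, \emph{Complete K\"ahler manifolds with nonnegative Ricci curvature}, arXiv:2404.08537.

\bibitem[MQ86]{Mat-Qui}
V.~Mathai and D.~Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986), 85--110.

\bibitem[Per02]{Per}
G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[SS13]{Sch-Sim}
F.~Schulze and M.~Simon, \emph{Expanding solitons with non-negative curvature operator coming out of cones}, Math. Z. 275 (2013), 625--639.

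\bibitem[Sha76]{Sha}
V.~A. Sharafutdinov, \emph{The radius of injectivity of a complete open manifold of nonnegative curvature}, Dokl. Akad. Nauk SSSR 231 (1976), 46--48.

\bibitem[Shi25]{Shi}
Y.~Shi, \emph{Minimal degrees, volume growth, and curvature decay on complete K\"ahler manifolds}, arXiv:2511.01263.

\bibitem[Xu26]{Xu}
G.~Xu, \emph{Integral of scalar curvature: sharp asymptotic bounds and rigidity}, arXiv:2609.26357.

\end{thebibliography}

\end{document}
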